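\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,tikz}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\g}{\mathfrak g}
\newcommand{\bd}{\mathsf b}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Os}{\mathcal O}
\newcommand{\Ob}{\overline{\mathcal O}}
\newcommand{\tr}{\operatorname{tr}}

\title{Non-split links with trivial link invariants of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are infinitely many non-split links, with a fixed number $k\geq2$ of components, whose HOMFLY-PT polynomial is that of the $k$--component unlink. More generally, for every $r$ there are such links which the colored HOMFLY-PT polynomial cannot tell from the unlink even when any $r$ components are colored by arbitrary partitions. The number of components is linear in $r$. The proof takes place in the oriented skein category. It combines a tangle which adds rational functions exactly, a tangle which is asymptotically an alternating form, and an estimate for sums of unit fractions.
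\end{abstract}

\maketitle

\section{Introduction}

Since the discovery of the Jones polynomial \cite{Jon} and of the HOMFLY-PT polynomial \cite{HOMFLY,PT}, it has been asked whether these invariants recognize trivial links. Distinct links with equal polynomials are plentiful: they arise from mutation, and Kanenobu \cite{Kan} found infinite families. It is much harder to match the polynomial of an \emph{unlink}. For the Jones polynomial this was achieved by Thistlethwaite \cite{Thi}, and Eliahou, Kauffman and Thistlethwaite \cite{EKT} then constructed infinite families with any number $k\geq 2$ of components. Other cancellations in the Kauffman bracket give knots with trivial Jones polynomial modulo powers of $2$ \cite{EF}, and Ren's counterexample to the wrapping number conjecture \cite{Ren}.

These constructions belong to $\mathfrak{sl}_2$. In the framework of Queffelec and Sartori \cite{QS}, the Reshetikhin-Turaev invariants \cite{RT} of all the Lie superalgebras $\gl_{m|n}$, with strands labeled by exterior powers, factor through one category depending on a parameter $\beta$. For generic $\beta$ this category yields the colored HOMFLY-PT polynomial. One may hope that the second variable, or a few higher labels, restore the information which the Jones polynomial loses.

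\emph{The purpose of this paper} is to show that they do not.

\subsection*{Links and tangles}

A \emph{coloring} of a link assigns a partition to each component. We call the partition with one box the \emph{vector color}. Coloring a component by the empty partition amounts to deleting it. All components are taken with framing zero.

\begin{maintheorem}[See theorem~\ref{thm:links}]
There is a constant $c$ with the following property. For every $r\geq 0$ there are an integer $k$ with $r+2\leq k\leq c(r+1)$ and infinitely many pairwise non-isotopic non-split oriented links with $k$ components, whose colored HOMFLY-PT polynomial equals that of the unlink for every coloring in which at most $r$ components do not have the vector color.
\end{maintheorem}

For $r=0$ we obtain non-split links with several components and trivial HOMFLY-PT polynomial, that is, a two-variable analogue of the links of \cite{Thi,EKT}. We know of no such link in the literature. By specialization \cite[section~8]{QS}, the theorem holds for all $\gl_{m|n}$ at once, with arbitrary exterior powers on any $r$ components.

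The result comes from a local statement.

\begin{maintheorem}[See theorem~\ref{thm:tangle}]
There is an oriented tangle with four endpoints which, for generic $\beta$, has the same image in the skein category as the split union of a cap, a cup and an unlink, but is not isotopic to such a union.
\end{maintheorem}

Let us state the limits of these results. We do not compute the constant $c$, and the examples are very large. The construction needs closed components, so it says nothing about knots or about links with few components. It also does not cover colorings in which all components have a higher label.

\subsection*{Strategy of the proof}

Two antiparallel strands form a band, which carries either the trivial or the adjoint representation. We consider tangles which act on these by $1$ and by a \emph{weight} $y$, and we want to reach $y=0$. Inserting tangles into each other tends to raise the degree of $y$, so an exact cancellation needs some mechanism.

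The first ingredient is a class of tangles with six endpoints, called \emph{cells}. Their skein classes are combinations of crossingless diagrams, and each cell has a \emph{ratio}, which is a rational function. There is an operation on pairs of cells which adds the ratios, up to an affine map. A binary tree of depth $n$ then adds $2^n$ inverses of weights, at the price of a factor $\kappa^n$. This factor has height linear in $n$, so there are far more summands than should be needed to compensate for it.

This is not enough, since all the summands may be bounded as the variable $z$ tends to infinity. The second ingredient removes this obstruction. It is a tangle containing two cells whose weight, in the limit of many full twists, is an alternating bilinear form of the two cells.

The use of crossingless diagrams for the HOMFLY-PT polynomial of special diagrams is classical, see \cite{Jae,DS,ALM}. So is the relation between bands and the flow polynomial, see \cite{FK}. Twisting a band to rescale its adjoint part is the mechanism behind \cite{Kan}.

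\subsection*{Structure of the paper}

Section~\ref{sec:skein} collects what we need about the skein category. In section~\ref{sec:cells} we introduce cells and their addition. Section~\ref{sec:sums} contains the arithmetic, and section~\ref{sec:form} the asymptotically alternating form. The main theorems are proved in section~\ref{sec:links}.

\section{The skein category}\label{sec:skein}

\subsection{Conventions}

We consider framed oriented tangles, possibly with closed components, modulo the relations
\[
X_+-X_-=zX_0,\qquad \text{positive curl}=a,\qquad \text{circle}=d=\frac{a-a^{-1}}{z}.
\]
For $a=q^\beta$ and $z=q-q^{-1}$ this is the quantized oriented Brauer category of \cite[section~2]{QS}, with $q$ inverted. The morphism spaces with $2k$ endpoints are free of rank $k!$ over $\Z[a^{\pm1},z^{\pm1}]$, see \cite{Tur}. We always invert $d$. The image of a tangle in this category is called its \emph{class}.

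A link diagram evaluates to $a^{\text{writhe}}P(L)$, where $P$ is the HOMFLY-PT polynomial. The unlink with $k$ components has $P=d^k$. We use two standard facts \cite{LM}:
\begin{itemize}
\item[(P1)] $P(L)=1$ for $a=q$, $z=q-q^{-1}$.
\item[(P2)] If $L$ has $k$ components, then $P(L)\in (az)^{-k}\Z[a^{\pm2},z^2]$, and the coefficient of $z^{-k}$ is non-zero.
\end{itemize}
Throughout the paper we set
\[
u=a^2,\qquad w=z^2,\qquad t=1+w=q^2-1+q^{-2},\qquad Q=d^2=\frac{u-2+u^{-1}}{w},
\]
and $R=\Z[u^{\pm1},w^{\pm1},(u-1)^{-1}]$. The ring $R$ consists of the elements of $\Z[a^{\pm1},z^{\pm1},d^{-1}]$ which are even both in $a$ and in $z$.

We write $V$ and $V^*$ for an upward and a downward strand. Setting $a=q^N$ gives a functor to $U_q(\gl_N)$--modules, which is injective on any given morphism space for large $N$ \cite[section~6.1]{QS}. Hence identities over $\mathbb Q(a,q)$ can be checked there. The simple summands of mixed tensor powers are the modules $L(\lambda;\mu)$ indexed by pairs of partitions. The twist acts on them by
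\begin{equation}\label{eq:twist}
a^{|\lambda|+|\mu|}q^{2\mathrm c(\lambda)+2\mathrm c(\mu)},
\end{equation}
where $\mathrm c$ is the sum of the contents of the boxes.

The endomorphisms of a word in $V$ and $V^*$ act on its highest weight line by a character $\chi$. This character is defined for generic $a$. It vanishes on morphisms which factor through a shorter word. On a braid it takes the value $q^i$, where $i$ is the signed number of crossings between equally oriented strands.

\subsection{Bands}

Let $\bd=V\otimes V^*$, which we picture as a band. Let $\pi_0\in\operatorname{End}(\bd)$ be $d^{-1}$ times the cap followed by the cup, and let $\pi_1=1-\pi_0$. We say that a band is \emph{off} or \emph{on} when it carries $\pi_0$ or $\pi_1$. The image of $\pi_1$ is denoted by $\g$. It corresponds to the adjoint representation of $\mathfrak{sl}_N$ and has dimension $Q-1$.

The \emph{junction} $J\in\operatorname{End}(\bd\otimes V)$ is $d$ times the diagram with a cap and a cup on the last two strands. Let $e=(\pi_1\otimes1)J(\pi_1\otimes1)$. Finally, let $M\in\operatorname{End}(\bd\otimes V)$ be the right-handed full twist of the strand with the band. Going upwards, the strand passes to the left behind the band and returns in front of it.

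\begin{lemma}\label{lem:M}
In $\operatorname{End}(\g\otimes V)$ we have
\begin{equation}\label{eq:M}
e^2=(Q-1)e,\qquad Me=u^{-1}e,\qquad M+M^{-1}=2+w+we.
\end{equation}
Closing the strand $V$ sends $e$ to $d$, and both $M$ and $M^{-1}$ to $dt$.
\end{lemma}

\begin{proof}
The statements about $e$ alone are immediate from the diagrams. We have $\g\otimes V=L((2);(1))\oplus L((1,1);(1))\oplus V$, and $e/(Q-1)$ is the projection onto the last summand. By \eqref{eq:twist}, the eigenvalues of $M$ are $q^2$, $q^{-2}$ and $u^{-1}$. Now \eqref{eq:M} follows from $q^2+q^{-2}=2+w$ and $u+u^{-1}=2+wQ$.

Closing $M$ and $M^{-1}$ gives a band with a meridian, in its two orientations. These diagrams differ by a rotation of the plane by $\pi$. This rotation acts trivially on $\operatorname{End}(\bd)$, so they have the same class. Closing the last identity of \eqref{eq:M} computes it.
\end{proof}

Let $\sigma$ be the positive crossing of two bands, and $\Theta$ the full twist on three bands. Write $[x]=(q^x-q^{-x})/z$.

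\begin{lemma}\label{lem:Theta}
On $\g^{\otimes3}$ the operator $\Theta$ is diagonalizable over $\mathbb Q(a,q)$, with eigenvalues of the form $\theta=u^iq^{2j}$, $|j|\leq6$. The only ones with $|j|=6$ are $q^{\pm12}$. If $E_\theta$ denotes the spectral projection, then for $X\in\operatorname{End}(\g^{\otimes3})$ the categorical trace satisfies
\[
\tr(E_{q^{12}}X)=\frac{[\beta-1][\beta]^2[\beta+1]^2[\beta+5]}{[2]^2[3]^2}\,\chi(X).
\]
\end{lemma}

\begin{proof}
The summands of $\g^{\otimes3}$ are modules $L(\lambda;\mu)$ with $|\lambda|=|\mu|\leq3$, on which $\Theta$ acts by $u^{|\lambda|-3}q^{2\mathrm c(\lambda)+2\mathrm c(\mu)}$. The extreme exponents occur only for $\lambda=\mu=(3)$ and $\lambda=\mu=(1,1,1)$. The first of these is the summand of highest weight. It has multiplicity one, and its dimension is given by Weyl's formula.
\end{proof}

\section{Graphical calculus for cells}\label{sec:cells}

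\subsection{Retractable tangles}

\begin{definition}
A tangle $T\colon\bd\to\bd$ is \emph{retractable} if closing it with a cup below and a cap above gives an unlink. Its class is then $a^id^j(\pi_0+y\pi_1)$ for some integers $i,j$. We call $y$ its \emph{weight}.
\end{definition}

The weight lies in $R$. This follows from (P2), since the above closure and the trace closure of $T$ have the same writhe, and their numbers of components differ by one.

A tangle with two endpoints is determined by its closure and the marked component. So closing one end of a retractable tangle gives a trivial arc at the other end, together with an unlink. In particular, retractable tangles are closed under composition, and their weights multiply.

We denote by $\Y\subset R$ the multiplicative set of all \emph{non-zero} weights. Full twists of the two strands have weight $u^{\pm1}$, and the band with a meridian has weight $t$. Hence $u^{\pm1},t\in\Y$.

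\subsection{Cells}

The endpoints of a tangle $\bd\otimes V\to\bd\otimes V$ form three adjacent pairs, or \emph{ports}. These are the lower and the upper end of the band, and the \emph{side port} formed by the two ends of $V$. A band can be glued to each of them. If $T$ is retractable of weight $y$, we write $G[y]$ for the result of gluing $T$ to the side port of $G$. The part of $G$ with side port off is $d^{-1}\tr_V(G)\otimes1$, and the gluing multiplies the remaining part by $y$.

\begin{definition}
A \emph{cell of type $(x,y)\in R^2$} is a tangle $C\colon\bd\otimes V\to\bd\otimes V$ such that:
\begin{enumerate}
\item closing either end of the band gives the split union of two trivial arcs at the other two ports and an unlink;
\item up to a factor $a^id^j$, the class of $C$ is $\pi_0\otimes1+(x-y)\,\pi_1\otimes1+ye$.
\end{enumerate}
If $y\ne0$, the \emph{ratio} of $C$ is $x/y$.
\end{definition}

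From now on we drop the factors $a^id^j$. Let us decompose the junction according to the ports which are on, the third port being the side port:
\[
J=J_\varnothing+J_{12}+J_{13}+J_{23}+J_{123}.
\]
These five elements form a basis of the span of the crossingless diagrams. Condition (2) says that the class of $C$ is $J_\varnothing+xJ_{12}+yJ_{123}$.

The braid $M$ satisfies (1) but not (2). The following lemma repairs this.

\begin{lemma}\label{lem:Z}
For $y\in\Y$ the tangle $Z_y=M[y]\circ M^{-1}[y]$ is a cell. On $\g\otimes V$ we have
\[
Z_y=(t^2-twy-wy^2)+y(1-y)tw\,e,
\]
and $Z_y$ acts on the image of $e$ by $\big(t+y(u-t)\big)\big(t+y(u^{-1}-t)\big)$.
\end{lemma}

\begin{proof}
Condition (1) is clear, and both factors act as the identity when the band is off. By lemma~\ref{lem:M}, on $\g\otimes V$ we have $M^{\pm1}[y]=t+y(M^{\pm1}-t)$. With $\alpha=(1-y)t$, the product is $\alpha^2+y^2+\alpha y(M+M^{-1})$. It remains to apply \eqref{eq:M}.
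\end{proof}

We fix the cell $Z=Z_{t^2}$ and denote its type by $(\xi,\eta)$. Both entries are non-zero, and $\eta=t^3(1-t^2)w$.

\subsection{Networks}

A \emph{network} is a trivalent graph in a disk, with two or three edges ending on the boundary, and with a cell or a junction at each vertex. Replacing the edges by flat bands gives a tangle. A \emph{state} is a set $\Sigma$ of edges, namely those which are on. Let $\operatorname{wt}(\Sigma)$ be the product over the vertices of the coefficients of the corresponding elements $J_I$. Let $\hat\Sigma$ be the graph formed by $\Sigma$ after collapsing the boundary of the disk to a vertex.

Recall that the flow polynomial of a graph is
\[
F=\sum_{\Sigma'}(-1)^{\#\text{edges}-|\Sigma'|}Q^{\nu(\Sigma')},
\]
where $\Sigma'$ runs over the sets of edges and $\nu$ is the first Betti number. It vanishes if the graph has a bridge, and is monic otherwise. For the circle it is $Q-1$, and for the theta graph it is $(Q-1)(Q-2)$.

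\begin{lemma}\label{lem:states}
The class of a network is a combination of crossingless diagrams. Normalize it so that the empty state contributes $1$. Then the coefficient of the basis element ($\pi_0$, $\pi_1$ or $J_I$) with a given set $I$ of ports on is
\[
\frac1{F_I}\sum_\Sigma \operatorname{wt}(\Sigma)F(\hat\Sigma).
\]
Here $\Sigma$ runs over the states whose boundary edges are given by $I$, and $F_I$ is $1$, $Q-1$ or $(Q-1)(Q-2)$ for $|I|=0$, $2$ or $3$.
\end{lemma}

\begin{proof}
Inserting $\pi_0+\pi_1$ on every edge reduces us to a network of junctions with projections on the edges. Its class is a multiple of the relevant basis element, and we find the multiple by closing it up with one more vertex. In a closed plane graph with $v$ vertices, the thickening of a spanning subgraph $\Sigma'$ has $v-|\Sigma'|+2\nu(\Sigma')$ boundary circles. Expanding $\pi_1=1-\pi_0$ therefore gives $F(\hat\Sigma)$, times a power of $d$ which does not depend on $\Sigma$.
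\end{proof}

\begin{lemma}\label{lem:weights}
If there is a cell of type $(x,y)$, then $x$ and $(Q-2)\eta y$ are weights. Moreover, there is $b_0\in w\Z[u^{\pm1},w]$ such that $b_k=b_0(1-u^k)\in\Y$ for all $k\neq0$. In particular $\pm b_1\in\Y$.
\end{lemma}

\begin{proof}
Closing the side port gives a retractable tangle of weight $x$. Alternatively, join the upper port to the side port by a band, and put a copy of $Z$ on this band with its side port pointing outwards. The result is retractable. Only the empty and the full state contribute, so the weight is $(Q-2)\eta y$.

Applying this to $Z_{u^k}$ and using $u^{\pm1}\in\Y$, we can take $b_0=(Q-2)w\eta t$. Finally, $-b_1=ub_{-1}$.
\end{proof}

\subsection{Addition}

Given two cells $C_1$ and $C_2$, consider the following network. The $Z_i$ are copies of $Z$, and each arrow starts at a side port.
\begin{equation}\label{eq:gate}
\begin{tikzpicture}[baseline=-1.2cm,>=stealth,v/.style={draw,circle,inner sep=1pt,minimum size=6.5mm}]
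\node[v] (C1) at (0,0) {$C_1$};
\node[v] (Z0) at (2,0) {$Z_0$};
\node[v] (C2) at (4,0) {$C_2$};
\node[v] (Z1) at (0,-1.2) {$Z_1$};
\node[v] (J) at (2,-1.2) {$J$};
\node[v] (Z2) at (4,-1.2) {$Z_2$};
\node[v] (Z3) at (2,-2.3) {$Z_3$};
\draw (-1,0) node[left] {lower} -- (C1) -- (Z0) -- (J);
\draw (C2) -- (5,0) node[right] {upper};
\draw (Z1) -- (J) -- (Z2);
\draw[->] (Z0) -- (C2);
\draw[->] (C1) -- (Z1);
\draw[->] (C2) -- (Z2);
\draw[->] (Z1) -- (Z3);
\draw[->] (Z2) -- (Z3);
\draw[->] (Z3) -- (2,-3.1) node[below] {side};
\end{tikzpicture}
\end{equation}
Thus the band of $C_1$ continues through $Z_0$ to $J$, and the side port of $Z_0$ feeds the band of $C_2$. The side port of $C_i$ leads through $Z_i$ to $J$. The side ports of $Z_1$ and $Z_2$ are joined by a band running through $Z_3$.

\begin{prop}\label{prop:gate}
There are $g_0,g_1,g_2\in R$ with $g_1g_2\ne0$ such that, for all cells $C_i$ of type $(x_i,y_i)$, the network \eqref{eq:gate} is a cell of type
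\[
\big(g_0y_1y_2+g_1(x_1y_2+y_1x_2),\ g_2y_1y_2\big).
\]
Both $g_1$ and $g_2$ divide elements of $\Y$.
\end{prop}

\begin{proof}
Closing the lower port undoes, in turn, $C_1$, $Z_0$, $C_2$, $Z_1$, $Z_2$ and $Z_3$. Closing the upper port undoes $C_2$, $Z_2$ and $Z_3$, which frees the side port. What remains has two endpoints, and its closure is an unlink by the first case. This proves condition (1).

We now apply lemma~\ref{lem:states}. If either end of the band of a cell is off, then all its ports are off. So if the lower port of the network is off, then the state is empty. If the upper port is off, then so is the side port. The lower port cannot be on alone, so again the state is empty.

Suppose that both of these ports are on. Then all three ports of $Z_0$ are on, and the following cases remain.
\begin{itemize}
\item The side ports of $C_1$ and $C_2$ are both off. Then the edge from $Z_0$ to $J$ is a bridge, and the state contributes $0$.
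\item Only the side port of $C_1$ is on. Then $Z_2$ and $Z_3$ are off, and $\hat\Sigma$ is a theta graph. The contribution to $J_{12}$ is $\xi\eta(Q-2)\,y_1x_2$.
\item Only the side port of $C_2$ is on. In the same way, the contribution is $\xi\eta(Q-2)\,x_1y_2$.
\item Both are on. The contributions are $y_1y_2$ times constants. Only the full state contributes to $J_{123}$. For this state $\hat\Sigma$ is the graph of the cube, which has no bridge.
\end{itemize}
This gives the formula, with $g_1=\xi\eta(Q-2)$ and $g_2\neq0$. The last claim follows from lemma~\ref{lem:weights}, applied to $Z$ and to \eqref{eq:gate} with $C_1=C_2=Z$.
\end{proof}

Set $r_*=g_0/g_2$, $\kappa=g_1/(g_2b_1)$ and $\rho=\xi/(\eta b_1)$.

\begin{corollary}\label{cor:tree}
Let $n\geq1$ and $s_1,\dots,s_{2^n}\in\pm\Y^{-1}$. There is a cell with ratio
\[
r_*+\kappa^n\rho\,(s_1+\dots+s_{2^n}),
\]
whose second entry divides an element of $\Y$. If $s_i=\pm y_i^{-1}$, then it contains for each $i$ one copy of a chosen retractable tangle of weight $y_i$, and the rest of the diagram depends only on the signs.
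\end{corollary}

\begin{proof}
Let $C_1$ and $C_2$ have ratios $r_1$ and $r_2$. Applying \eqref{eq:gate} to $C_1[b_1]$ and $C_2[-b_1]$ gives the ratio $r_*+\kappa(r_1-r_2)$. Iterate this along a binary tree of depth $n$. The constant $r_*$ cancels at each level except the last. At the $i$--th leaf use the cell $Z[\pm b_1][y_i]$, which has ratio $\pm\rho/y_i$, with the appropriate sign.
\end{proof}

\section{Sums of unit fractions}\label{sec:sums}

\subsection{The field $\K$}

Choose an ideal $\mathfrak p\subset R$ which is maximal among those disjoint from $\Y$. It is prime, and $\K=\Y^{-1}(R/\mathfrak p)$ is a field. The reason for this choice is the following tautology:
\begin{equation}\label{eq:principle}
\text{a weight which vanishes in $\K$ vanishes in $R$.}
\end{equation}
Divisors of elements of $\Y$ are non-zero in $\K$. In particular $r_*,\kappa,\rho$ are defined in $\K$, we have $\kappa\rho\ne0$, and $u$ has infinite order.

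Let $S\subset\K$ be the image of $\pm\Y^{-1}$, and let $A$ be the subring of $\K$ consisting of the finite sums of elements of $S$. For $f\in A$ let $\ell(f)$ be the least number of terms in such a sum. Notice that $u^{\pm1},t^{-1}\in S$.

Fix an algebraic closure $\overline\K$, and elements $a,z,q\in\overline\K$ with $a^2=u$, $z^2=w$ and $q-q^{-1}=z$.

\begin{lemma}\label{lem:A}
We have $A[t]=\K$, so that every element of $\K$ lies in $t^cA$ for large $c$. If $t\notin A$, then all elements of $1+t^{-1}A$ are units of $A$, and $u^iq^{2j}\ne1$ for $(i,j)\ne(0,0)$.
\end{lemma}

\begin{proof}
The ring $A[t]$ contains $\Z[u^{\pm1},w]$ and the inverse of $b_1$, which is a multiple of $w(u-1)$. Hence it contains $R/\mathfrak p$, and it is all of $\K$.

Suppose that $t\notin A$, and let $f\in1+t^{-1}A$. Then $f\neq0$, so $t^{-c}\in fA$ for some $c$. Since $t^{-1}$ is invertible modulo $f$, we get $fA=A$. If $u^iq^{2j}=1$ with $j\ne0$, then $q^{\pm2}$, and hence $t$, are integral over $A$. As $t^{-1}\in A$, this forces $t\in A$. The case $j=0$ is excluded since $u$ has infinite order.
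\end{proof}

\subsection{Moderate sequences}

For an integer polynomial $F$, let $\|F\|$ be the sum of the absolute values of its coefficients.

\begin{definition}
A sequence $(f_n)_{n\geq1}$ in $A$ is \emph{moderate} if there are a constant $C$ and elements $s_1,\dots,s_k\in S$ such that $f_n=F_n(s_1,\dots,s_k)$ for integer polynomials $F_n$ with $\deg F_n\leq Cn$ and $\|F_n\|\leq C^n$.
\end{definition}

Moderate sequences form a ring $\Os$. For $f\in A$ it contains the constant sequence $f$ and the sequence $(f^n)$. If $(f_n)$ is moderate, then so is $(f_{Ln})$ for each positive integer $L$.

\begin{lemma}\label{lem:carry}
For every $K>1$ there are positive integers $c,p$ with $\ell(pt^{-c})\leq pK^{-c}$.
\end{lemma}

\begin{proof}
If $\K$ has positive characteristic, let $p$ be the characteristic. Otherwise give $A\otimes\mathbb C$ the submultiplicative seminorm
\[
|f|=\inf\Big\{\sum|c_s|\ :\ f=\sum_{s\in S}c_ss\Big\},
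\]
where the sums are finite. Its separated completion is zero or a commutative Banach algebra.

A character $\varphi$ of this algebra satisfies $|\varphi(s)|\leq1$ for all $s\in S$. Suppose that $\varphi(t^{-1})\ne0$. Then $\varphi$ extends from $A$ to $A[t]=\K$. We get $|\varphi(u)|=1$ and
\[
|\varphi(b_0)|\cdot|1-\varphi(u)^k|=|\varphi(b_k)|\geq1\qquad\text{for all }k\geq1.
\]
This is impossible, because the powers of $\varphi(u)$ come arbitrarily close to $1$. So every character kills $t^{-1}$, and the spectral radius formula gives $|t^{-c}|<K^{-c}$ for some $c$.

Thus $t^{-c}=\sum c_ss$ with $\sum|c_s|<K^{-c}$. The solutions $(c_s)$ with a given finite support form an affine space defined over $\mathbb Q$. Taking real parts and approximating, we may assume that the $c_s$ are rational. Let $p$ be a common denominator.
\end{proof}

\begin{prop}\label{prop:short}
If $(f_n)$ is moderate, then $\ell(t^{-n}f_n)$ is bounded by a polynomial in $n$.
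\end{prop}

\begin{proof}
Let $C\geq1$ and $F_n$ be as in the definition, and apply lemma~\ref{lem:carry} with $K>C$. After adding variables, $pt^{-c}$ is the value of an integer polynomial $G$ with $\|G\|\leq pK^{-c}$.

Starting from $F^{(0)}=F_n$, divide the coefficients by $p$, rounding towards zero. This gives $F^{(j)}=E^{(j)}+pH^{(j)}$, where the coefficients of $E^{(j)}$ have absolute value less than $p$, and $\|H^{(j)}\|\leq\|F^{(j)}\|/p$. Set $F^{(j+1)}=GH^{(j)}$. With $j_0=\lfloor n/c\rfloor$, we have in $A$
\[
t^{-n}f_n=\sum_{j<j_0}t^{-(n-cj)}E^{(j)}+t^{-(n-cj_0)}F^{(j_0)}.
\]
The powers of $t$ which appear belong to $S$. Each $E^{(j)}$ has bounded coefficients and degree $O(n)$ in a fixed number of variables. Finally, $\|F^{(j_0)}\|\leq C^nK^{c-n}$ is bounded.
\end{proof}

\section{An asymptotically alternating form}\label{sec:form}

\subsection{The highest weight line}

For $G\in\operatorname{End}(\bd\otimes V)$ let $G^\circ\in\operatorname{End}(V^*\otimes\bd)$ be its rotation by $\pi$ in the plane, and let
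\[
\hat G=(\sigma\otimes1)(1_\bd\otimes G)(\sigma^{-1}\otimes1)\in\operatorname{End}(\bd\otimes\bd\otimes V).
\]
In $\hat G$ the second band moves aside, passing in front of the first, so that $G$ acts on the first band. Define $\Omega(H,G_1,G_2)\in\operatorname{End}(\bd^{\otimes3})$ as
\[
(1_{\bd\otimes\bd}\otimes\mathrm{cap}\otimes1_\bd)\circ
\Big(\big(\hat H\circ(1_\bd\otimes G_1)\circ\hat M\big)\otimes G_2^\circ\Big)\circ
(1_{\bd\otimes\bd}\otimes\mathrm{cup}\otimes1_\bd).
\]
Thus we insert a circle between the second and the third band. From bottom to top, its left side meets the first band through $M$, the second band through $G_1$, and the first band through $H$. Its right side meets the third band through $G_2$.

In the next lemma all three bands are on, and $h=M-t$.

\begin{lemma}\label{lem:chi}
We have $\chi\,\Omega(H,M^{-1}e,e)=0$ for every $H$, and
\[
\chi\,\Omega(h,M^{-1},e)=d(1-q^{-2})=-\chi\,\Omega(h,M^{-1}e,1).
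\]
\end{lemma}

\begin{proof}
The projections $\pi_1$ can be slid along the bands to the top or the bottom, and $\chi(\pi_1)=1$. So we may replace $e$ by $J$.

If $G_2=e$, then the circle becomes part of the left strand of the third band. Straightening this strand gives
\[
\chi\,\Omega(H,G_1,e)=d\,\chi(H)\chi(G_1)\chi(M).
\]
Since $\chi(e)=0$, $\chi(M)=q^2$ and $\chi(h)=1-q^{-2}$, this proves the first two formulas.

For the last one, recall that $M^{-1}e=ue$. In $\Omega(H,e,1)$ the circle becomes part of the right strand of the second band, which is oriented downwards. Push the free right side of the circle back into this strand. The strand now has two separate fingers: a lower one, which points down and carries $M$, and an upper one, which points up and carries $H$.

Slide the root of each finger to a height between the two crossings $\sigma^{\pm1}$ belonging to it. These crossings cancel under $\chi$. For each finger we are left with a downward strand on the left of the first band. The finger leaves this strand, passes in front of the band and turns down or up. Its left edge then meets the band through a morphism $G$. Denote the value of $\chi$ on these two diagrams by $\varphi_\downarrow(G)$ and $\varphi_\uparrow(G)$. Then
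\[
\chi\,\Omega(H,e,1)=d\,\varphi_\uparrow(H)\varphi_\downarrow(M).
\]
Clearly $\varphi_\uparrow(1)=1$. We compute three more values by following the strand along its orientation.
\begin{itemize}
\item In $\varphi_\downarrow(M)$ the strand crosses the band four times: in front, behind, in front, in front. The last two passages cancel and leave a left-handed full twist. So $\varphi_\downarrow(M)=q^{-2}$.
\item In $\varphi_\uparrow(M^{-1})$ it crosses in front, in front, behind, in front. The first two passages cancel and leave a right-handed full twist. So $\varphi_\uparrow(M^{-1})=q^2$.
\item In $\varphi_\uparrow(e)$ the two downward strands are exchanged, with one positive crossing between them and one negative curl. So $\varphi_\uparrow(e)=dqa^{-1}$.
\end{itemize}
By \eqref{eq:M} we have $h=1+we-M^{-1}$. Since $wdqa^{-1}=(q^2-1)(1-u^{-1})$, we obtain $\varphi_\uparrow(h)=u^{-1}(1-q^2)$. Altogether,
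\[
\chi\,\Omega(h,M^{-1}e,1)=u\cdot d\cdot u^{-1}(1-q^2)\cdot q^{-2}=-d(1-q^{-2}).\qedhere
\]
\end{proof}

Let $\epsilon=e/(Q-1)$ and $G_i=\lambda_i\epsilon+\mu_i(1-\epsilon)$. By the lemma, $\chi\,\Omega(H,M^{-1}G_1,G_2)$ never contains a term in $\lambda_1\lambda_2$. For $H=h$ it has the form
\begin{equation}\label{eq:alt}
\chi\,\Omega(h,M^{-1}G_1,G_2)=\frac{d(1-q^{-2})}{Q-1}(\mu_1\lambda_2-\lambda_1\mu_2)+\mathrm{const}\cdot\mu_1\mu_2.
\end{equation}

\subsection{The tangles $T_m$}

Let $C_1,C_2$ be cells and $m\geq1$. We define $T_m(C_1,C_2)\colon\bd\to\bd$ by closing the second and the third band of
\[
\Theta^{2m}\sigma_1\sigma_2\circ\Omega\big(M[t^m],\,M^{-1}Z^mC_1,\,Z^mC_2\big),
\]
where $\sigma_i$ denotes $\sigma$ acting on the bands $i$ and $i+1$.

Because of $\sigma_1\sigma_2$, the three bands join into a single one. A cap at its end retracts along it and undoes every cell and every $M^{\pm1}$. Hence $T_m(C_1,C_2)$ is retractable. The band is on or off along its whole length, and $\Omega$ acts by $d$ when it is off. So the weight of $T_m(C_1,C_2)$ is
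\begin{equation}\label{eq:weight}
\frac1{d(Q-1)}\sum_\theta\theta^{2m}\tr\Big(E_\theta\,\sigma_1\sigma_2\,\Omega\big(t+t^mh,\,M^{-1}Z^mC_1,\,Z^mC_2\big)\Big).
\end{equation}

Fix a cell $C_*$ of ratio $r_*$, by applying corollary~\ref{cor:tree} with $n=1$ and $s_1=-s_2$. Let $C$ be any cell whose second entry $y$ is non-zero in $\K$, and write its ratio in $\K$ as $r_*+\delta$. By linearity, the weight of $T_m(C,C_*)$ in $\K$ is
\begin{equation}\label{eq:ND}
y\,(N_m+\delta D_m),
\end{equation}
where $N_m,D_m\in\K$ do not depend on $C$. Here $D_m$ is the weight of $T_m(\mathrm{id},C_*)$, the identity being a cell of type $(1,0)$. In particular $D_m^{-1}\in S$ whenever $D_m\ne0$.

\begin{prop}\label{prop:approx}
Suppose that $t\notin A$. Then there are an integer $c$ and moderate sequences $(f_m)$, $(f'_m)$ such that, for all large $m$, we have $D_m\ne0$ and
\[
N_m/D_m=t^{c-m}\big(f_m+f'_mD_m^{-1}\big).
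\]
\end{prop}

\begin{proof}
Let $\Ob$ be the $\overline\K$--span of $\Os$ in the ring of sequences indexed by $m$, and let $\varpi=(t^{-m})$. The elements $\omega_\pm=q^{\pm2}/t$ are the roots of $X^2-(1+t^{-1})X+t^{-2}\in A[X]$. Hence a sequence of integer polynomials in $\omega_\pm$, of degree $O(m)$ and norm $e^{O(m)}$, lies in $\Ob$. Set $P_\pm=(\omega_\pm^{12m})$.

\emph{Step 1: the leading terms.} The $E_\theta$ are Lagrange polynomials in $\Theta$, and $Q-1=[\beta-1][\beta+1]$. So by lemma~\ref{lem:A} all denominators in \eqref{eq:alt} and \eqref{eq:weight} are non-zero in $\overline\K$. The same holds for the dimension in lemma~\ref{lem:Theta}.

Write $Z=\lambda\big(\epsilon+\zeta(1-\epsilon)\big)$ on $\g\otimes V$. By lemma~\ref{lem:Z} we have $\lambda\in t^6(1+t^{-1}A)$ and $\lambda\zeta\in-t^5(1+t^{-1}A)$. Hence $t\zeta$ is a unit of $A$, and $(\zeta^m)$ is $\varpi$ times a unit of $\Os$.

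Let $\Lambda=t^{13}\lambda^2\zeta$, and let $C_i$ have second entry $y_i$ and ratio $r_i$. After dividing \eqref{eq:weight} by $y_1y_2\Lambda^m$, the summand of $\theta$ becomes
\[
(\theta/t^6)^{2m}\,\zeta^{-m}\,\tr\big(E_\theta\,\sigma_1\sigma_2\,\Omega(h+t\varpi,M^{-1}G_1,G_2)\big),
\]
where $G_i=(r_i+Q-2)\epsilon+\zeta^m(r_i-1)(1-\epsilon)$.

If $\theta=u^iq^{\pm2j}$ with $0\leq j\leq5$, then $\theta/t^6=u^i\omega_\pm^jt^{j-6}$. So this summand lies in $\varpi\Ob$.

If $\theta=q^{12}$, we use lemma~\ref{lem:Theta} and \eqref{eq:alt}. There is no term in $\lambda_1\lambda_2$, so the trace is divisible by $\zeta^m$. Moreover,
\[
\mu_1\lambda_2-\lambda_1\mu_2=\zeta^m(Q-1)(r_1-r_2).
\]
Therefore this summand is congruent modulo $\varpi\Ob$ to a non-zero constant times $P_+(r_1-r_2)$. The case $\theta=q^{-12}$ follows by applying $q\mapsto-q^{-1}$, which fixes $a$ and $z$, to the generic formulas.

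Set $N'=(N_m/\Lambda^m)$ and $D'=(D_m/\Lambda^m)$. We have shown that
\[
N'\in\varpi\Ob,\qquad D'\in c_+P_++c_-P_-+\varpi\Ob\qquad\text{with }c_\pm\in\overline\K^\times.
\]

\emph{Step 2: inverting $D'$.} We have $(\omega_++\omega_--1)^2=\omega_+\omega_-$, so $\omega_+$ and $\omega_-$ generate the unit ideal of $\Z[\omega_+,\omega_-]$. Raising a corresponding expression of $1$ to the power $24m$ gives $P_+U_++P_-U_-=1$ with $U_\pm\in\Ob$. Since $P_+P_-=\varpi^{24}$, the element $c_+^{-1}P_+U_+^2+c_-^{-1}P_-U_-^2$ is inverse to $D'$ modulo $\varpi$. Hence $D'$ is invertible modulo every power of $\varpi$.

Choose $L\geq1$ with $t^{-L}\Lambda\in A$, and write
\begin{equation}\label{eq:inv}
D'D^*=1-\varpi^LE\qquad\text{with }D^*,E\in\Ob.
\end{equation}
Fix a $\K$--linear projection $\overline\K\to\K$. By lemma~\ref{lem:A} it sends each element of $\Ob$ into $t^c\Os$ for some $c$. If $D_m=0$, then projecting \eqref{eq:inv} gives $1\in t^{c-Lm}A$. For large $m$ this contradicts $t\notin A$. So for large $m$ we have $D_m\neq0$, and
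\[
\frac{N_m}{D_m}=N'_mD^*_m+\frac{N'_mE_m\,(t^{-L}\Lambda)^m}{D_m}.
\]
Since $N'\in\varpi\Ob$ and $N_m,D_m\in\K$, projecting this identity proves the claim.
\end{proof}

\section{Link invariants}\label{sec:links}

\subsection{A tangle of weight zero}

\begin{theorem}\label{thm:tangle}
There is a retractable tangle $T$ of weight $0$ with a closed component whose deletion gives a retractable tangle $T'$ of non-zero weight. In particular, $T$ has the class of the split union of a cap, a cup and an unlink (suitably framed), but is not isotopic to such a union.
\end{theorem}

\begin{proof}
Let $C$ be a cell with second entry $y$ and ratio $r_*+\delta$ in $\K$. For each large $n$ we turn $C$ into a retractable tangle whose weight in $\K$ is $y(N+\delta D)$, where $D\ne0$, in such a way that
\[
\tau_n=-\frac{N}{D\,\kappa^n\rho\,(u-1)}
\]
lies in $A$ and $\ell(\tau_n)$ is bounded by a polynomial in $n$.

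If $t\in A$, we close the side port of $C$, so that $N=r_*$ and $D=1$. In this case $A=\K$, so $(t^n\tau_n)$ is moderate, and proposition~\ref{prop:short} applies.

If $t\notin A$, we choose $L\geq0$ with $t^{-L}\kappa^{-1}\in A$, and take $T_m(C,C_*)$ with $m=(L+2)n$. By \eqref{eq:ND} and proposition~\ref{prop:approx},
\[
\tau_n=t^{-n}\cdot(t^{-L}\kappa^{-1})^n\cdot\frac{t^{c-n}}{\rho(1-u)}\cdot\big(f_m+f'_mD_m^{-1}\big).
\]
For large $n$ the third factor agrees with a moderate sequence. Since $D_m^{-1}\in S$, proposition~\ref{prop:short} applies again.

Now fix $n$ so large that $\ell(\tau_n)<2^{n-1}$. Then $(u-1)\tau_n$ is a sum of an even number, at most $2^n-2$, of elements of $S$. We complete this sum to exactly $2^n$ terms by adding pairs $t^{-1},-t^{-1}$. At least one pair is added. Let $C$ be the cell given by corollary~\ref{cor:tree}, where the weights $t$ in these pairs are realized by single meridians. Its ratio satisfies $\delta=-N/D$. The resulting retractable tangle $T$ has weight zero in $\K$, and hence in $R$ by \eqref{eq:principle}.

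Deleting one of these meridians replaces a term $t^{-1}$ by $1$. This changes $\delta$ by $\kappa^n\rho\,w/t\neq0$, so the new weight is non-zero.
\end{proof}

\subsection{Non-split links}

We use two properties of the colored HOMFLY-PT polynomial, which are immediate from its definition by cabling. It is multiplicative under split union. It also satisfies the skein relations inside any ball in which all strands have the vector color.

\begin{theorem}\label{thm:links}
There is a constant $c$ such that for every $r\geq0$ there are an integer $k$ with $r+2\leq k\leq c(r+1)$ and infinitely many pairwise non-isotopic non-split links with $k$ components which have the following property:
\begin{itemize}
\item[$(*_r)$] for every coloring in which at most $r$ components do not have the vector color, the colored HOMFLY-PT polynomial equals that of the unlink with the same colors.
\end{itemize}
\end{theorem}

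\begin{proof}
Let $T$ and $T'$ be as in theorem~\ref{thm:tangle}, and let $y'\ne0$ be the weight of $T'$. Suppose that closing $T$ with a cup and a cap gives $k_0$ components. By (P1) the trace closure of $T$ has polynomial $d^{k_0-1}$, so by (P2) it has $k_0-1$ components. Hence one arc of $T$ joins the two lower endpoints, and the other joins the two upper endpoints.

For $j\in\Z$ let $L_j$ be the trace closure of the composite of $2r+1$ copies of $T$ and $j$ full twists. It has $(2r+1)(k_0-1)$ components, and each of them meets at most two copies of $T$.

\emph{The links $L_j$ satisfy $(*_r)$.} Given a coloring as in $(*_r)$, some copy of $T$ has only the vector color. Without changing the invariant, we can replace this copy by a cap, a cup and $k_0-2$ circles, suitably framed. The result is an unlink, since the composite of the other copies is retractable. So the invariant is $a^i$ times that of the unlink, where $i$ accounts for the change of framing on components with the vector color. The same $i$ arises when all components have the vector color. Hence $i=0$ by (P1).

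\emph{So do their non-split pieces.} Write $L_j$ as a split union of non-split links. The polynomial of each piece divides a power of $d$ in $\Z[a^{\pm1},z^{\pm1}]$. So it is a unit times a product of powers of $a-1$ and $a+1$. By (P1) it is a power of $d$, and by (P2) the exponent is the number of components. By multiplicativity, each piece satisfies $(*_r)$.

\emph{There are infinitely many pieces.} Replacing every copy of $T$ by $T'$ gives a sublink of $L_j$ with polynomial
\[
d^{\,i}\big(1+(Q-1)u^jy'^{\,2r+1}\big),
\]
where $i$ does not depend on $j$. These polynomials are pairwise distinct.

If a piece has at most $r+1$ components, then $(*_r)$ with the empty color shows that all its sublinks have the polynomial of an unlink. Suppose that the pieces with at least $r+2$ components fell into finitely many isotopy classes. Then the sublinks of all the $L_j$ would have only finitely many polynomials, a contradiction. So there are infinitely many such pieces, and infinitely many of them have the same number $k\leq(2r+1)(k_0-1)$ of components.
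\end{proof}

\end{document}
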